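\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Sym}{Sym}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cC}{{\mathcal{C}}}
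\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[A local limit theorem for word maps]{A local limit theorem for word maps on the finite special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $w$ is a word in $r$ letters which is not a proper power, $q$ is fixed and $n$ is large, then the equation $w(g_1,\ldots,g_r)=a$ has $(1+O(q^{-cn}))|\SL_n(\F_q)|^{r-1}$ solutions for every regular element $a$ of $\SL_n(\F_q)$. This yields an asymptotic formula for the fiber of any nontrivial word map over any regular element.
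\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be a fixed finite field and let $G=\SL_n(\F_q)$. Denote by $F$ the free group on $x_1,\ldots,x_r$. Each $w\in F$ defines a word map $G^r\to G$. In this paper, we determine the asymptotic size, as $n\to\infty$, of the fiber of this map over each individual regular element of $G$.

\begin{definition}
A matrix is \emph{regular} if its minimal and characteristic polynomials are equal. An element of $F$ is a \emph{non-power} if it is not of the form $v^d$ with $v\in F$ and $d\ge 2$.
\end{definition}

Thus a regular element need not be semisimple, and every monic polynomial of degree $n$ with constant term $(-1)^n$ is the characteristic polynomial of a regular element of $G$.

\begin{theorem} \label{main}
Let $w\in F$ be a non-power. There exist $c>0$ and $N$, depending only on $w$ and $q$, such that for every $n\ge N$ and every regular $a\in G$,
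\begin{equation*}
\left| \frac{|\{g\in G^r : w(g)=a\}|}{|G|^{r-1}} -1 \right| \le q^{-cn}.
\end{equation*}
\end{theorem}

Estimating the fibers of word maps is one of the basic problems about them; see \cite{BG} for a survey. Larsen \cite[Question 3.1]{La} and Shalev \cite[Problem 4.7]{Sh} asked whether the values of a non-power are almost uniformly distributed in finite simple groups. Their question concerns the $L^1$ norm, and so the size of most fibers. Such $L^1$ estimates were proved for the commutator by Garion and Shalev \cite{GS}, and for products of two nontrivial words in disjoint variables by Larsen, Shalev and Tiep \cite[Theorem 1]{LST}.

Much less is known about a prescribed fiber. Larsen and Shalev \cite{LS} proved the upper bound $|G|^{r-\eps(w)}$ for every nontrivial $w$. An asymptotic formula was obtained in \cite[Theorem 4]{LST} for products of at least $2\cdot 10^{18}l^4$ disjoint nontrivial words of length at most $l$; there the distribution is a long convolution, and character bounds apply. For a general word, fixed $q$ and regular $a$, we know of no earlier upper bound essentially better than $q^n|G|^{r-1}$, which follows from invariance under conjugation. Theorem \ref{main} removes the factor $q^n$ and supplies the matching lower bound. Note that a regular conjugacy class has measure $q^{-n+o(n)}$, so that even an $L^1$ estimate with error $q^{-cn}$, where $c<1$, does not determine the size of a given fiber.

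Every nontrivial word is a power of a non-power, and every root of a regular element is regular. Moreover, the matrices with a given squarefree characteristic polynomial form one regular conjugacy class of $\GL_n(\F_q)$. Hence Theorem \ref{main} implies:

\begin{corollary}
Let $w$, $c$ and $n$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] For every $d\ge1$ and every regular $a\in G$, the number of solutions of $w(g)^d=a$ is
$(1+O(q^{-cn}))\,|\{b\in G: b^d=a\}|\,|G|^{r-1}$.
\item[(ii)] Let $P$ be a squarefree monic polynomial of degree $n$ with $P(0)=(-1)^n$, whose irreducible factors have degrees $n_1,\ldots,n_j$. The probability that $w(g)$ has characteristic polynomial $P$ is $(1+O(q^{-cn}))(q-1)/\prod_i(q^{n_i}-1)$.
\end{itemize}
\end{corollary}

The proof of Theorem \ref{main} is a circle method for the characteristic polynomial of $w(g)$. The major arcs are treated in Section \ref{section local}. For the minor arcs, we perturb $g_1$ by a matrix of small rank, which perturbs $w(g)$ once for each occurrence of $x_1^{\pm1}$ in $w$. In Section \ref{section unpredictable} we show that the first of these perturbations is almost unpredictable given $w(g)$ and the others. This uses the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}. In Section \ref{section perturbations} we study a single perturbation by means of Kloosterman sums, and in Section \ref{section fibers} we combine these results.

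\begin{remark}
Some hypothesis on $a$ is necessary: the fiber of the commutator over the identity has size $|G|$ times the number of conjugacy classes of $G$. We do not treat non-regular elements or other classical groups, and our constants depend on $q$.
\end{remark}

\section{Local statistics of word values} \label{section local}

\subsection{Notations}
We may assume that the non-power $w$ is cyclically reduced, of length $\ell$, with first letter $x_1$. Let $w_i$ be its prefix of length $i$. Since $w$ is a non-power and is not conjugate to $w^{-1}$, we have:
\begin{itemize}
\item[(W)] A reduced word of length at least $\ell$ can be read along the cyclic word $w$ in at most one way, that is, from at most one position and in at most one direction.
\end{itemize}

Let $V$ be the space of columns (vectors) and $V^*$ the space of rows (covectors) of length $n$ over $\F_q$. We write $P_y$ for the characteristic polynomial of a matrix $y$, and we fix a nontrivial additive character $\psi$ of $\F_q$. Throughout, $g$ is a uniformly random element of $G^r$, and other random objects are uniform and independent unless stated otherwise. An element of $F$ in a matrix formula is evaluated at the tuple under discussion.

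We always assume that $n$ is large. Constants may depend on $q$, $w$ and on parameters fixed before $n$, except that those in exponents $O(L)$ depend only on $q$ and $w$. A quantity is \emph{negligible} if it is $O(q^{-cn})$ for some constant $c>0$. We use freely that a nonzero polynomial of degree at most $n$ has $q^{o(n)}$ divisors.

\begin{notation}
Let $e_1=1,e_2,\ldots,e_k$ be the exponents of the successive occurrences of $x_1^{\pm1}$ in $w$. Let $v_j$ be the prefix of $w$ preceding the $j$th occurrence if $e_j=1$, and ending with it if $e_j=-1$. The $v_j$ are distinct members of $\{w_0,\ldots,w_{\ell-1}\}$, and $v_1=1$. The \emph{translates} of a vector $u$ and of a covector $\ph$ are the $v_ju$ and the $\ph v_j^{-1}$. For $\sigma\in G$, put $\sigma g=(\sigma g_1,g_2,\ldots,g_r)$. Then
\begin{equation} \label{perturb}
w(\sigma g)=\sigma\,(v_2\sigma^{e_2}v_2^{-1})\cdots(v_k\sigma^{e_k}v_k^{-1})\,w(g).
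\end{equation}
For an $s\times n$ matrix $\Phi$, let $T_\Phi$ be the abelian subgroup $\{1+U\Phi:\Phi U=0\}$ of $G$.
\end{notation}

\subsection{Coincidences}
Let $\cT$ be a finite set of reduced words closed under taking prefixes. For $\xi_1,\ldots,\xi_d\in V^*$, let $E$ be the span of the $\xi_i\gamma$ with $\gamma\in\cT$, and let $E_\nu$ be the span of those for which also $\gamma x_\nu\in\cT$. Put $\chi=\dim E-\sum_\nu\dim E_\nu$ and $N=d|\cT|$. The next lemma follows the method of \cite{LS}, \cite{EJ} and \cite{EPS}.

\begin{lemma} \label{coincidences}
\textup{(i)} For $e\ge0$, the expected number of tuples $(\xi_1,\ldots,\xi_d)$ with $\chi\le -e$ is at most $q^{2(d+e)N-en}$.

\textup{(ii)} Let $M$ be a $d\times d$ matrix over $\F_q[F]$, with entries supported on $\cT$, which is invertible over a skew field containing $\F_q[F]$. Then $\E|\ker M(g)|\le q^{2dN}$.
\end{lemma}

\begin{proof}
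(i) We may assume $2N<n$. Choose the $\xi_i$ at random, and reveal the $\xi_i\gamma$ in order of the length of $\gamma$. A step which applies $g_\nu^{\pm1}$ is \emph{forced} if its result follows by linearity from the values of $g_\nu$ already revealed. All other steps, including the choices of the $\xi_i$, are \emph{free}. There are $d+\sum_\nu\dim E_\nu$ free steps. Call a free step a \emph{coincidence} if its result lies in the span of the earlier results. There are $d-\chi$ coincidences. The result of a free step is uniform on $V^*$ or on the complement of a proper subspace, so it is a coincidence with conditional probability at most $q^{N-n}$. Thus $\chi\le-e$ has probability at most $(Nq^{N-n})^{d+e}$.

(ii) Consider the right submodule of all $\lambda\in\F_q[F]^d$ with $\sum_i\xi_i\lambda_i(g)=0$. Each step increases by at most one the dimension of the space of those $\lambda$ which involve only revealed terms. At a forced step a new element is obtained from an old one by multiplying by $x_\nu^{\pm1}$, and at a free step which is not a coincidence there is no new element. So the elements supported on $\cT$ lie in a submodule with $d-\chi$ generators. If $(\xi_1,\ldots,\xi_d)M(g)=0$, this submodule contains the columns of $M$, and hence $\chi\le0$. Now apply (i).
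\end{proof}

We shall use the skew field of Malcev--Neumann series \cite{Ne} for a bi-invariant order on $F$ in which $w>1$. In particular, for every nonzero $Q\in\F_q[t]$,
\begin{equation} \label{kernel}
\E|\ker Q(w(g))|\le q^{2\ell\deg Q+2}.
\end{equation}

\subsection{A linear system attached to $w$}
Let $Z\in G$, and let $\cC$ be a subspace of $(V^*)^\ell$, with elements $(c_0,\ldots,c_{\ell-1})$. Let $R_j$ be the span of all the $c_iZ^{j'}$ with $0\le j'\le j$. The numbers $\dim R_{j+1}/R_j$ are non-increasing in $j$.

\begin{definition}
Let $J\ge1$, let $X$ be a finite dimensional space, and let $Y=(Y_1,\ldots,Y_r)$ be subspaces of $X\oplus X$. We define $\cH_J(Y)$ to be the space of tuples $(\eta_0,\ldots,\eta_\ell)$ of linear maps $R_J\to X^*$ such that:
\begin{itemize}
\item[(H1)] If the $i$th letter of $w$ is $x_\nu$, then $\eta_{i-1}(\xi)(z')=\eta_i(\xi)(z)$ for all $\xi\in R_J$ and $(z,z')\in Y_\nu$. If it is $x_\nu^{-1}$, the same holds with $\eta_{i-1}$ and $\eta_i$ interchanged.
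\item[(H2)] $\eta_\ell(\xi)=\eta_0(\xi Z)$ for all $\xi\in R_{J-1}$.
\item[(H3)] $\sum_{i<\ell}\eta_i(c_i)=0$ for all $(c_i)\in\cC$.
\end{itemize}
\end{definition}

\begin{lemma} \label{model}
For every $J_0\ge0$ and $\eps>0$ there exist $n_0\ge m_0\ge1$ and $X$, $Y$, with $\dim Y_1=n_0-m_0$ and $\dim X=\dim Y_\nu=n_0$ for $\nu>1$, such that for all $n$, $Z$, $\cC$ and all $J\ge J_0+n_0$,
\begin{equation*}
\dim\cH_J(Y)\le\eps m_0\dim R_J+3\ell m_0\dim R_J/R_{J_0}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $\eps<1$. Put $p=\eps/(3\ell)$, and choose in turn large integers $b$, $D$, $\Lambda$. Let $\Omega$ be a finite quotient of $F$ in which no nontrivial reduced word of length at most $2\Lambda+2$ is trivial. From its Cayley graph, with edges $\omega\to\omega x_\nu$, delete a maximal set of $x_1$-edges at mutual distance greater than $D$. Let $n_0=|\Omega|$ and let $m_0$ be the number of deleted edges. By maximality, $m_0/n_0$ is bounded below in terms of $D$. Let $X$ have basis $\Omega$, and let $Y_\nu$ be spanned by the pairs $(\omega x_\nu,\omega)$ coming from the remaining edges.

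Form a graph on $(\Z/\ell)\times\Omega$ by joining $(i-1,\omega w_{i-1})$ to $(i,\omega w_i)$, for $1\le i\le \ell$, whenever the underlying edge remains. We call its components \emph{strands}. They are cycles and $km_0$ paths. A strand is \emph{long} if it has more than $\Lambda$ edges, and \emph{short} otherwise. All cycles are long, and there are at most $\ell n_0/\Lambda\le\eps m_0/3$ long strands. A short strand embeds in the Cayley graph and runs between two distinct deleted edges, so it has more than $D$ edges. We can therefore choose in each short strand $b$ \emph{windows} at mutual distance at least $\ell$, a window being a set $\{(i,\omega w^jw_i): 0\le i<\ell,\ 0\le j\le J_0\}$ of consecutive vertices.

A strand \emph{crosses} a vertex $(i,\omega)$ if it contains $(i',\omega)$ for some $i'\ne i$. A short strand cannot cross two windows of the same short strand. Indeed, by the choice of $\Omega$ the two strands would run along the same path between the two crossings, contrary to (W). Mark all long strands, and mark each short strand independently with probability $p$. A given short strand then has a window crossed only by marked strands, except with probability at most $(1-p^{\ell^2(J_0+1)})^b\le p$. Mark the exceptional strands as well. For some outcome, at most $\eps m_0$ strands are marked.

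For $\eta\in\cH_J(Y)$, write $\eta_i^\omega=\eta_i(\cdot)(\omega)\in R_J^*$. By (H1), $\eta_{i-1}^{\omega w_{i-1}}=\eta_i^{\omega w_i}$ along each edge of a strand. Require each $\eta_\ell^\omega$ to vanish on a fixed complement of $R_{J-1}$ in $R_J$, and each $\eta_0^\omega$ to vanish on a fixed complement of $R_{J-1}Z$. These are $2n_0\dim R_J/R_{J-1}\le2\dim R_J/R_{J_0}$ linear conditions. By (H2), they ensure that $\eta$ vanishes on a strand as soon as it vanishes at one of its vertices. With at most $\eps m_0\dim R_J$ further conditions, $\eta$ vanishes on the marked strands.

In an unmarked strand, take a window crossed only by marked strands. By (H3) and (H1), $\eta_0^{\omega w^j}$ vanishes on $R_0$ for $0\le j\le J_0$. By (H2), $\eta_0^{\omega w^{J_0}}$ then vanishes on $R_{J_0}$. So $\dim R_J/R_{J_0}$ more conditions for each of the at most $\ell m_0$ unmarked strands force $\eta=0$.
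\end{proof}

\begin{lemma} \label{direct}
Let $L\ge1$ and let $Q\ne0$ have degree at most $L$. The probability that there exist $\xi_0,\ldots,\xi_{\ell-1}\in V^*$, not all zero, with $\xi_iQ(w(g))=0$ and $\sum_i\xi_iw_i=0$, is at most $q^{-n+O(L)}$.
\end{lemma}

\begin{proof}
Let $\cT$ be the set of prefixes of $w^{\deg Q}$. By Lemma \ref{coincidences}(i), it suffices to show that such a tuple has $\chi<0$. Let $Z=w(g)$ and let $\cC$ be the line spanned by $(\xi_i)$. Lemma \ref{model}, with $J_0=n$ and $\eps<1/n$, gives $Y$ and $J$ with $\dim\cH_J(Y)<m_0$.

Consider the linear maps $\zeta:E\to X^*$ such that $\zeta(\xi)(z')=\zeta(\xi g_\nu)(z)$ for all $\nu$, $\xi\in E_\nu$ and $(z,z')\in Y_\nu$. They form a space of dimension at least $n_0\chi+m_0\dim E_1$. Since $E=\sum_iR_Jw_i$, the formula $\eta_i(\xi)=\zeta(\xi w_i)$ embeds this space in $\cH_J(Y)$. As $E_1\ne0$, we get $\chi<0$.
\end{proof}

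\subsection{Local statistics}

\begin{proposition} \label{local}
There exists $c_0>0$ with the following property. Let $L\ge1$, and let $Q$ be monic of degree at most $L$ with $Q(0)\ne0$. Let $f$ be a function on $G$, with $|f|\le1$, such that $f(y)$ depends only on the $\F_q[t]$-module $V/Q(y)V$, on $P_y$ modulo $t^LQ$, and on the coefficients of $t^{n-1},\ldots,t^{n-L}$ in $P_y$. Then
\begin{equation*}
|\E f(w(g))-\E_{y\in G}f(y)|\le q^{-c_0n+O(L)}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\cO=\F_q[t]/Q$. Call square matrices $A$, $A'$ over $\cO$ equivalent if $A\oplus1=S(A'\oplus1)S'$, for identity blocks of some sizes, with $\det S\det S'=1$. Let
\begin{equation*}
\Pi(y)=\big(\det(1-zy),\ \det(1-zy^{-1})\big)\bmod z^{L+1},
\end{equation*}
an element of the multiplicative group of pairs of truncated series with constant term $1$. The \emph{state} of $y$ consists of $\Pi(y)$ and the class of $t-y$. It determines $f(y)$. We shall show that the law of the state of $W=w(g)$ is almost invariant under a Markov chain.

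Let $u\in V$ and $\ph\in V^*$ be random. Let $U$ have columns $v_ju$ and let $\Phi$ have rows $\ph v_j^{-1}W$. Put
\begin{equation*}
\cG=\{v_i^{-1}w^sv_j:|s|\le L\},\qquad \pi=(\ph\gamma u)_{\gamma\in\cG}.
\end{equation*}
Conditioned on $\pi_1=\ph u=0$, the matrix $W'=w((1+u\ph)g)$ has the same law as $W$. By \eqref{perturb}, $W'=W+UC\Phi$, where $C$ is a triangular $k\times k$ matrix with diagonal $(e_j)$ which depends only on $\pi$. There is a similar formula for $W'^{-1}$. By the identity $\det(1-AB)=\det(1-BA)$, the ratio $\Pi(W')/\Pi(W)$ is a function $\beta(\pi)$ of $\pi$ alone. This function is surjective. Indeed, if $\pi$ is supported on the $w^s$ with $s\ne0$, then (W) gives
\begin{equation*}
\beta(\pi)=\Big(1-\sum_{s=1}^L\pi_{w^s}z^s,\ 1+\sum_{s=1}^L\pi_{w^{-s}}z^s\Big).
\end{equation*}

Write $U=U_0+Q(W)U_1$ and $\Phi=\Phi_0+\Phi_1Q(W)$, column by column and row by row, where $U_0$ and $\Phi_0$ lie in fixed complements of $Q(W)V$ and $V^*Q(W)$, and all terms depend linearly on $U$ or $\Phi$. Let $B=(Q(t)-Q(W))/(t-W)$, so that $(t-W)B=-Q(W)$ over $\cO$. By row and column operations, $t-W'$ is equivalent to each of
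\begin{equation} \label{border}
\begin{pmatrix} t-W&U\\ C\Phi&1\end{pmatrix}
\quad\mbox{and}\quad
\begin{pmatrix} t-W&U_0\\ C\Phi_0&1+CD\end{pmatrix},
\quad\mbox{where } D=\Phi BU_1+\Phi_1BU_0.
\end{equation}

We claim that for all $g$ outside a set of density $q^{-n/(8k)+O(L)}$, the unconditioned law of $(U_0,\Phi_0,D,\pi)$ is within $q^{-n/4+O(L)}$ of uniform in total variation. By \eqref{kernel} we may assume $\dim\ker Q(W)\le n/(8k)$, so it suffices to bound the nontrivial Fourier coefficients by $q^{-n/2}$. A nontrivial character involving only $(U_0,\Phi_0)$ has mean zero, outside the events of Lemma \ref{direct} for $g$ and $Q$, and for the inverse transpose of $g$ and the reciprocal of $Q$.

Any other character has the form $\psi(\ph Su+\mbox{linear terms})$, and its mean has absolute value at most $q^{-\rk S}$. If $U_0=0$ and $z_1,\ldots,z_k$ are the columns of $U_1$, then
\begin{equation} \label{system}
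Q(W)z_j-v_ju=0,\qquad Su=\sum_{i,j}v_i^{-1}Wf_{ij}(W)z_j+\sum_{\gamma\in\cG}\lambda_\gamma\gamma u.
\end{equation}
Here the scalars $\lambda_\gamma$ and the polynomials $f_{ij}$, of degree less than $\deg Q$, are determined by the character and are not all zero. The equations \eqref{system} with $Su=0$ are given by a square matrix over $\F_q[F]$ of size $k+1$, whose Schur complement is
\begin{equation*}
\sum_{i,j}v_i^{-1}wf_{ij}(w)Q(w)^{-1}v_j+\sum_\gamma\lambda_\gamma\gamma.
\end{equation*}
This Malcev--Neumann series is nonzero: if $f_{ij}\ne0$ then the power series $f_{ij}/Q$ has infinitely many terms, and by (W) the element $v_i^{-1}w^sv_j$ determines $(i,s,j)$ when $s$ is large. By Lemma \ref{coincidences}(ii), outside an event of probability $q^{-n/4+O(L)}$, all these $q^{O(L)}$ systems have kernels of dimension at most $n/4$. The condition $U_0=0$ has codimension at most $n/8$, so $\rk S\ge n/2$. This proves the claim.

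Now consider the Markov chain on states which borders the matrix by $k$ random rows and columns over $\cO$, and independently multiplies $\Pi$ by $\beta(\pi)$, for $\pi$ uniform subject to $\pi_1=0$. This is well defined on equivalence classes. The complements chosen above map bijectively to the two cokernels of $t-W$ over $\cO$, so a random border can be reduced to the second form in \eqref{border} with uniform entries. By the claim, one step changes the law of the state of $W$ by at most $q^{-n/(8k)+O(L)}$.

Run the chain for $n^2q^{|\cG|}$ steps. Each value of $\beta$ has probability at least $q^{-|\cG|}$, so $\Pi$ becomes uniform up to an error $e^{-n^2}$. Except with probability $Lq^{n-n^2}$, the top $n$ rows of the added columns give a surjection onto $\cO^n$. In that case column operations replace the initial block by $0$ and leave the added rows uniform. So, up to these errors, the final law depends neither on the initial state nor on $\beta$, but only on the number of added rows. Take this number to be the same, by running the chains longer if necessary, for $w$ and for the word $x_1$. The proposition follows.
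\end{proof}

\section{Unpredictability of translates} \label{section unpredictable}

\subsection{Generalities}
We need two lemmas on random sequences of vectors.

\begin{lemma} \label{greedy}
Let $E$, $E'$ be finite dimensional spaces and let $M:E\to\Hom(\F_q^N,E')$ be linear. For any $z_1,\ldots,z_b\in E$ and random $z_1',\ldots,z_b'\in E$,
\begin{equation*}
\E\dim\sum_i\im M(z_i')\ge\dim\sum_i\im M(z_i)-4N\sqrt b.
\end{equation*}
\end{lemma}

\begin{proof}
For random $z,z'$, write $\E\rk M(z)=\rho$ and $\E\dim(\im M(z)+\im M(z'))=2\rho-\kappa$. We first show that $\rk M(z_0)\le\rho+2\kappa$ for every $z_0$. The map $M(z+z')$ factors through $\im M(z)\oplus\im M(z')$. By Sylvester's rank inequality, the sum of the row spaces of $M(z)$ and $M(z')$ has expected dimension at most $\rho+\kappa$. Hence the sum of the row spaces of $M(z')$, $M(z)$ and $M(z+z_0)$ has expected dimension at most $\rho+2\kappa$. It contains the row space of $M(z_0)$.

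Let $\rho(i,j)$ be the expected dimension of the sum of the images for $z_{i+1},\ldots,z_b$ and $j$ random vectors, and let $\Delta(i,j)=\rho(i,j+1)-\rho(i,j)\in[0,N]$. The preceding inequality, in the quotient of $E'$ by this sum, gives
\begin{equation*}
\rho(i-1,j)\le\rho(i,j+1)+2\big(\Delta(i,j)-\Delta(i,j+1)\big).
\end{equation*}
Thus for every $d\ge0$,
\begin{equation*}
\rho(0,0)\le\rho(0,d)\le\rho(b,b)+dN+2\sum_{i=1}^b\big(\Delta(i,d+i-1)-\Delta(i,d+i)\big).
\end{equation*}
Average over $0\le d<\lceil\sqrt b\,\rceil$.
\end{proof}

The \emph{rank distance} between two sequences $(z_i)$, $(z_i')$ is the dimension of the span of the $z_i-z_i'$.

\begin{lemma} \label{transport}
For every $\gamma>0$ there exists $\delta>0$ such that the following holds. If $\dim E=2n$, $b\le rn$, and $\cS\subset E^b$ has density at least $q^{-\delta n^2}$, then the expected rank distance from a random element of $E^b$ to $\cS$ is at most $\gamma n$.
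\end{lemma}

\begin{proof}
Let $(z_i)$ be uniform on $\cS$, and let $p_i$ be $|E|$ times the conditional probability of $z_i$ given $z_1,\ldots,z_{i-1}$. Then $\prod_i p_i\le q^{\delta n^2}$, and the negative part of $\log p_i$ has bounded mean. So for small $\delta$, the expected number of $i$ with $p_i>q^{\gamma n/8}$ is at most $\gamma n/4$.

Let $B$ be the span of $\lceil\gamma n/2\rceil$ random vectors, and let $z_i''$ be $z_i$ plus a random element of $B$. A nontrivial character of $E$ is trivial on $B$ with probability at most $q^{-\gamma n/2}$. By Parseval's identity, averaging over $B$ turns a measure of density at most $q^{\gamma n/8}$ and mass at most $1$ into one at expected distance at most $q^{-\gamma n/8}$ from a constant. So the law of $z_i''$, given $B$ and the past, is at expected total variation distance at most $\Pr(p_i>q^{\gamma n/8})+q^{-\gamma n/8}$ from uniform. Couple it optimally with a uniform $z_i'$, successively for $i=1,\ldots,b$. Then $(z_i')$ is uniform on $E^b$, and $z_i-z_i'\in B$ for all but an expected $\gamma n/4+o(1)$ indices.
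\end{proof}

\subsection{Linear relations}
The next proposition says that $w(g)$ does not reveal any large space of linear relations among the prefixes $w_i(g)$.

\begin{proposition} \label{relations}
For every $\beta>0$ there exists $\delta>0$ with the following property. For each $Z\in G$, let $\cC(Z)$ be a subspace of $(V^*)^\ell$ of dimension at least $\beta n$. Then the probability that $\sum_ic_iw_i(g)=0$ for all $(c_i)\in\cC(w(g))$ is at most $q^{-\delta n^2}$.
\end{proposition}

\begin{proof}
Fix $Z$ and $\cC=\cC(Z)$. Let $\cS$ be the set of tuples which are $\GL_n(\F_q)$-conjugate to a tuple with value $Z$ satisfying the relations in $\cC$. Since there are $q^{O(n)}$ conjugacy classes, it suffices to show that $\cS$ has density less than $q^{-\delta n^2}$, for some $\delta>0$ independent of $Z$ and $\cC$. Suppose that it does not.

Put $\eps=\beta/(8\ell)$, so that $\dim R_0\ge8\eps n$. Starting from $0$, iterate the map $J_0\mapsto J_0+n_0$ of Lemma \ref{model}. Within $\lceil3\ell/\eps\rceil$ steps we find $J=J_0+n_0$ with $\dim R_J/R_{J_0}\le\eps n/(3\ell)$, and $n_0$ is bounded in terms of $\beta$. Let $m=m_0\lfloor n/n_0\rfloor$. Taking $\lfloor n/n_0\rfloor$ copies of the system of Lemma \ref{model} inside $X=V$, we obtain $Y$ with $\dim Y_1\le n-m$, $\dim Y_\nu\le n$ and $\dim\cH_J(Y)\le2\eps mn+O(n)$. Each element of $Y_\nu$ imposes at most $\ell n$ conditions in (H1), and these depend linearly on that element. We apply Lemma \ref{greedy} for $\nu=1,\ldots,r$ in turn. It shows that if $Y_1$ is spanned by $n-m$ random vectors of $V\oplus V$, and every other $Y_\nu$ by $n$ random vectors, then
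\begin{equation} \label{upper}
\E\dim\cH_J(Y)\le2\eps mn+O(n^{3/2}).
\end{equation}

For a subspace $V_1\subset V$ of codimension $m$ and a tuple $g$, let $Y(g,V_1)$ consist of the graphs of $g_1|_{V_1},g_2,\ldots,g_r$. For fixed $V_1$ this takes at most $q^{rn^2-mn}$ values, each at most $q^{mn}$ times. So at least $q^{rn^2-mn-\delta n^2-O(1)}$ values $Y$ are each taken by at least $q^{mn-\delta n^2-O(1)}$ tuples in $\cS$. Fix such a $Y$. If $g\in\cS$ is one of these tuples, and $ygy^{-1}$ has value $Z$ and satisfies the relations, then $\eta_i(\xi)=\xi yw_i(g)$ defines an element of $\cH_J(Y)$. Here $\eta_0$ is injective and $\eta_1(\xi)=\eta_0(\xi)g_1$, so each element arises from at most $q^{m(n-\dim R_J)}$ tuples. Therefore
\begin{equation} \label{lower}
\dim\cH_J(Y)\ge8\eps mn-\delta n^2-O(1).
\end{equation}

Letting $V_1$ vary and taking all bases of the $Y_\nu$, we see that \eqref{lower} holds on a subset of $(V\oplus V)^{rn-m}$ of density at least $q^{-\delta n^2-O(1)}$. A change of rank distance $d$ alters $\dim\cH_J(Y)$ by at most $\ell nd$. For small $\delta$, Lemma \ref{transport} now contradicts \eqref{upper}.
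\end{proof}

\subsection{Containers for subspaces}
We use two results of additive combinatorics. The first is contained in the asymmetric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.35]{TV}, and the second is \cite[Theorem 1.1]{GGMT}.

\begin{fact} \label{BSG}
Let $\cA$, $\cD$ be nonempty finite subsets of an abelian group. Suppose that $|\cA|\le M|\cD|$, and that $a+d=a'+d'$ has at least $2\alpha|\cA||\cD|^2$ solutions with $a,a'\in\cA$ and $d,d'\in\cD$, where $M\ge10$ and $0<\alpha\le1$. For every $\eps>0$ there are $K=O_\eps(\alpha^{-O_\eps(1)}M^\eps)$ and a set $\Lambda$, with $|\Lambda+\Lambda|\le K|\Lambda|$ and $|\Lambda|\le K|\cA|$, some translate of which contains at least $|\cD|/K$ elements of $\cD$.
\end{fact}

\begin{fact} \label{PFR}
A nonempty finite subset $\Lambda$ of an $\F_p$-vector space with $|\Lambda+\Lambda|\le K|\Lambda|$ is covered by $(2K)^{O(p^3)}$ cosets of a subgroup of size at most $|\Lambda|$.
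\end{fact}

\begin{lemma} \label{containers}
For all $D,\eps,\delta>0$ there exists $c>0$ with the following property. Let $E$ be an $\F_q$-space of dimension at most $Dn$, and let $\cB\subset E$. There is a family of at most $q^{\delta n^2}$ subspaces of $E$, each of size at most $q^{\eps n}|\cB|$, such that every subspace $\Gamma$ with $|\Gamma\cap\cB|\ge q^{-cn}|\Gamma|$ lies in a member of the family.
\end{lemma}

\begin{proof}
Choose a small $\gamma>0$, and then a small $\gamma'>0$. For nonempty $\cA\subset E$, let $\Sym(\cA)$ be the set of $z$ with $|\cA\cap(\cA+z)|\ge q^{-\gamma'n}|\cA|$. By the Cauchy--Schwarz inequality, Fact \ref{BSG} applies to every nonempty $\cD\subset\Sym(\cA)$, with $2\alpha=q^{-2\gamma'n}$ and $M=q^{Dn}$. Together with Fact \ref{PFR}, it shows that a proportion $q^{-\gamma n/2}$ of $\cD$ lies in a coset of a subgroup of size at most $q^{\gamma n}|\cA|$. Removing such cosets one at a time, we cover $\Sym(\cA)$ by at most $q^{\gamma n}$ of them. Fix such a covering for each $\cA$.

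Let $\Gamma$ be as in the statement. Put $\cB_0=\cB$, $\rho_0=q^{-cn}$ and $\rho_{i+1}=\rho_i^2/2$. Suppose that $\cB_i$ has relative density at least $\rho_i$ in $\Gamma$. Then for a proportion at least $\rho_{i+1}$ of the $z\in\Gamma$, the set $\cB_i\cap(\cB_i+z)$ has relative density at least $\rho_{i+1}$ in $\Gamma$. If one of these $z$ is not in $\Sym(\cB_i)$, let $\cB_{i+1}=\cB_i\cap(\cB_i+z)$ and continue. The process stops at some $i\le D/\gamma'$, and for small $c$ we have $\rho_{i+1}\ge q^{-\gamma n}$.

It follows that one of the subgroups $\Lambda$ in the covering of $\Sym(\cB_i)$ meets $\Gamma$ in a subgroup of index at most $q^{2\gamma n}$. The group $\Lambda+\Gamma$ has size at most $q^{3\gamma n}|\cB|$, and is generated by $\Lambda$ and $O(\gamma n)$ further elements. There are $q^{O(n)}$ possibilities for $\cB_i$ and $\Lambda$, and so $q^{O(\gamma Dn^2)}$ for $\Lambda+\Gamma$. Take the largest $\F_q$-subspace of each of these groups.
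\end{proof}

\subsection{Unpredictability}
Fix $s\ge1$. Suppose we are given random \emph{side data}, independent of $g$, which include a list of $o(n)$ vectors and covectors. Let $U$ be a random $n\times s$ matrix which, given $g$ and the side data, takes each value with probability at most $q^{-sn+o(n)}$.

\begin{definition}
An object is \emph{known} if it is a function of the side data, of $w(g)$, of the translates of the listed vectors and covectors, and of $v_2U,\ldots,v_kU$.
\end{definition}

For example, suppose that $\sigma=1+U\Phi\in T_\Phi$ and $\sigma'=1+U'\Phi'\in T_{\Phi'}$, where the rows of $\Phi$, $\Phi'$ and the columns of $U'$ are given combinations of listed ones. Then $\sigma^{-1}w(\sigma\sigma'g)$ is known, by \eqref{perturb}.

\begin{proposition} \label{unpredictable}
For every $\eps>0$ there exists $\delta>0$, depending only on $\eps$, $s$, $q$ and $w$, with the following property. Let $\cB$ be a known set of at most $q^{(s-\eps)n}$ matrices. For each value of the side data, and all $g$ outside a set of density $q^{-\delta n^2}$, the conditional probability that $U\in\cB$ is at most $q^{-\delta n}$.
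\end{proposition}

\begin{proof}
Fix the side data. The translates of the list take $q^{o(n^2)}$ values. For each such value and each value $Z$ of $w(g)$, the event $U\in\cB$ says that $(w_iU)_{0\le i<\ell}$ lies in a certain subset of $(V^s)^\ell$ of density at most $q^{-\eps n}$. Let $\Gamma_g$ be the subspace of all $(w_iU')_{0\le i<\ell}$ with $U'\in V^s$.

Let $\delta'>0$, and apply Lemma \ref{containers} with $s\ell$, $\eps/2$ and $\delta'$. Either the subset has relative density less than $q^{-cn}$ in $\Gamma_g$, which gives the required bound, or $\Gamma_g$ lies in one of $q^{\delta'n^2+o(n^2)}$ subspaces of codimension at least $\eps n/2$, the list of which depends only on $Z$. Projecting the annihilator of such a subspace to a suitable one of the $s$ columns gives a space $\cC(Z)$ of relations as in Proposition \ref{relations}, with $\beta=\eps/(2s)$. Take $\delta'$ small and sum the bound of that proposition over the list.
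\end{proof}

\section{Perturbations of bounded rank} \label{section perturbations}

\subsection{Relations among covectors}
For $\ph\in V^*$ and $y\in G$, let $\df(\ph,y)$ be the codimension of the span of the $\ph y^i$. Put $\cyc(\ph,y)=1$ if $\df(\ph,y)=0$, and $\cyc(\ph,y)=0$ otherwise. If $\ph u=0$, then $\df(\ph,(1+u\ph)y)=\df(\ph,y)$ and
\begin{equation} \label{rank one}
P_{(1+u\ph)y}=P_y-t\,\ph\adj(t-y)\,u.
\end{equation}
The coefficients of $\ph\adj(t-y)$ have the same span as the $\ph y^i$. So \eqref{rank one} takes each value for at most $q^{\df(\ph,y)}$ vectors $u$.

Let $\Phi$ have rows $\ph_1,\ldots,\ph_K$. A \emph{relation} for $\Phi$ under $y$ is a row $p\in\F_q[t]^K$ with $\sum_i\ph_ip_i(y)=0$. Equivalently, the row
\begin{equation*}
N_p=p\,\Phi\,(t-y)^{-1}
\end{equation*}
has polynomial entries. Its degree is then less than $\deg p=\max_i\deg p_i$. If $p$ is a nonzero relation of least degree $d$, then the $d$ coefficients of $N_p$ are linearly independent, since a dependence among them is a nonzero relation of smaller degree.

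For random $\Phi$, a row whose entries have greatest common divisor $Q$ is a relation with probability $q^{-n}|\ker Q(y)|$. Summing over $Q$ and using \eqref{kernel}, we find that for $K\ge2\ell+2$,
\begin{equation} \label{count}
\E\,|\{\mbox{nonzero relations for $\Phi$ under $w(g)$ of degree}<d\}|=O(q^{Kd-n}).
\end{equation}

\begin{lemma} \label{balanced}
Fix $j\ge1$ and $s\ge2\ell+2$. Let $Z=w(g)$, let $\Psi$ and $\Phi$ be random matrices of sizes $j\times n$ and $s\times n$, and let $y$ be random in $T_\Phi Z$. The probability that $\Psi$ has a nonzero relation under $y$ of degree at most $d$ is $O(q^{jd-n})$.
\end{lemma}

\begin{proof}
Write $y=(1+U\Phi)Z$. Let $p$ be a nonzero relation of least degree $d'\le d$, and put $N=p\Psi(t-y)^{-1}$. Then
\begin{equation} \label{lift}
N(t-Z)=p\,\Psi+(NU)\,\Phi Z.
\end{equation}
So $(p,NU)$ is a relation of degree $d'$ for the rows of $\Psi$ and $\Phi Z$ under $Z$. It determines $N$, and hence arises from at most $q^{s(n-d')}$ of the at least $q^{sn-s^2}$ matrices $U$. Apply \eqref{count} and sum over $d'$.
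\end{proof}

\begin{corollary} \label{defect}
Let $\eps>0$ and let $\ph$ be random. The probability that $\df(\ph,w(g))>\eps n$ is negligible.
\end{corollary}

\begin{proof}
Let $\sigma=1+U\Phi$ be random in $T_\Phi$, with $\Phi$ as above. The tuple $\sigma g$ is uniform and independent of $\ph$ and $\Phi$. By Lemma \ref{balanced} with $j=1$, outside a negligible event the $y\in T_\Phi w(\sigma g)$ with $\df(\ph,y)>\eps n$ form a proportion at most $q^{-\eps n/2}$ of this coset. Since $\sigma^{-1}w(\sigma g)$ is known, Proposition \ref{unpredictable} shows that $w(\sigma g)$ is one of them with negligible probability.
\end{proof}

\subsection{Determinants of size two}
Fix a monic polynomial $P_0$ of degree $n$. All estimates below are uniform in $P_0$.

\begin{notation}
For monic $P$ of degree $n$, let
\begin{equation*}
f(P)=q^n\,\mathbf 1(P=P_0)=\sum_\theta\psi(\theta(P-P_0)),
\end{equation*}
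where $\theta$ runs over the linear forms on the polynomials of degree less than $n$. For nonzero $\Delta$ of degree at most $L$, let $\cI(\Delta,L)$ be the space of multiples of $\Delta$ of degree less than $n-L$. The \emph{height} of $\theta$ is the least $L$ such that $\theta$ vanishes on some $\cI(\Delta,L)$. Let $f_L$ be the part of the above sum over the $\theta$ of height at most $L$.
\end{notation}

The function $f_L$ is real and has at most $q^{3L+1}$ terms, and $f-f_L$ has sum zero on every coset of every $\cI(\Delta,L)$.

Let $\kappa_1+\kappa_2=n$ with $\kappa_i\ge0.49n$, and let $1\le L\le n/100$. Let $M^0$ be a $2\times2$ matrix over $\F_q[t]$ whose $i$th row has degree $\kappa_i$ and whose determinant is monic of degree $n$. For nonzero $\Delta$ of degree at most $L$, we call a \emph{box} the set of all $M\equiv M^0\pmod\Delta$ such that the $i$th row of $M-M^0$ has degree less than $\kappa_i-L$. Put $\Theta(M)=(f-f_L)(\det M)$ if the entries of the second column of $M$ are coprime, and $\Theta(M)=0$ otherwise.

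\begin{fact}[Weil \cite{We}] \label{Weil}
Let $\chi$ be a nontrivial additive character of a finite field $\Bbbk$. For $\alpha,\beta\in\Bbbk$ with $\alpha\ne0$, one has $|\sum_{z\ne0}\chi(\alpha/z+\beta z)|\le2|\Bbbk|^{1/2}$.
\end{fact}

\begin{lemma} \label{box}
On any box, $|\E\,\Theta|\le q^{-n/50+O(L)}$ and $\E|\Theta|\le q^{O(L)}$.
\end{lemma}

\begin{proof}
Write $M=\left(\begin{smallmatrix}z_1&b\\z_2&d\end{smallmatrix}\right)$, with superscript $0$ for the entries of $M^0$. Either $\deg b=\kappa_1$ or $\deg d=\kappa_2$, and by symmetry we assume the former. The determinant maps the box into the coset $\det M^0+\cI(\Delta,L)$. For $P$ in this coset, let $\nu(P)$ be the number of $M$ in the box with $\det M=P$ and $\gcd(b,d)=1$. We shall show that
\begin{equation} \label{nu}
\nu(P)=\nu_0+O(q^{n-n/50+O(L)}),
\end{equation}
where $\nu_0$ does not depend on $P$. This implies both assertions, because the box has $q^{2n-O(L)}$ elements, $\nu_0\le q^n$, and $f-f_L$ has sum zero on the coset and $\sum_P|f-f_L|(P)\le q^{n+O(L)}$.

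Put $L'=L+\deg\Delta$. Write $z_1=z_1^0+\Delta z$, $z_2=z_2^0+\Delta z'$ and $d=d^0+\Delta d'$, where $\deg z<\kappa_1-L'$ and $\deg z',\deg d'<\kappa_2-L'$. The equation $\det M=P$ becomes
\begin{equation*}
zd-z'b=R,\qquad R=(P-z_1^0d+z_2^0b)/\Delta,
\end{equation*}
where $R$ is a polynomial of degree less than $n-L'$. The bound on $\deg z'$ follows from the others. So $\nu(P)$ counts the coprime pairs $(b,d)$ for which the residue of $R/d$ modulo $b$ has degree less than $\kappa_1-L'$.

Let $\psi_b$ be $\psi$ applied to the coefficient of $t^{\kappa_1-1}$ in the residue modulo $b$. The condition is detected by averaging $\psi_b(\beta R/d)$ over $\deg\beta<L'$. The term $\beta=0$ gives $\nu_0$. Let $\beta\ne0$. The polynomials $b$ of degree $\kappa_1$ for which $\gcd(b,P)$ or the squareful part of $b$ has degree greater than $n/20$ number at most $q^{\kappa_1-n/40+o(n)}$, and we bound their contribution trivially.

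For any other $b$, let $b_1$ be the product of the primes which divide $b$ exactly once and do not divide $\beta\Delta P$. Then $\deg b_1\ge0.39n-3L$. The residue of $d'$ is uniform on a subspace of $\F_q[t]/b$ of codimension at most $0.02n+2L$. Expanding the indicator of this subspace in characters, we are reduced to the complete averages
\begin{equation*}
\E_{d'\bmod b}\ \mathbf 1(\gcd(b,d)=1)\,\psi_b(\beta R/d+\beta'd'),
\end{equation*}
at the cost of a factor $q^{0.02n+2L}$. These averages factor over the prime powers dividing $b$. Modulo a prime factor of $b_1$ we have $R/d\equiv P/(\Delta d)-z_1^0/\Delta$, so Fact \ref{Weil} applies. Bounding the other factors by $1$, we get $q^{o(n)-\deg b_1/2}$. This proves \eqref{nu}.
\end{proof}

\subsection{A bilinear estimate}
Let $\Psi$ be a random $2\times n$ matrix, with rows $\ph$ and $\ph'$. A random element of $T_\Psi$ is $(1+u\ph)(1+u'\ph')$, with $u$, $u'$ random in $\ker\Psi$. So by \eqref{rank one}, for every $y\in G$,
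\begin{equation} \label{L1}
\E_{\tau\in T_\Psi}\cyc(\ph,\tau y)f(P_{\tau y})\le q^2.
\end{equation}

\begin{proposition} \label{bilinear}
Let $\eta>0$ be sufficiently small, and put $L=\lfloor\eta n\rfloor$. There exist $s\ge1$ and $c>0$ with the following property. Let $Z=w(g)$, and let $\Phi$ be a random $s\times n$ matrix. Outside a negligible event, every function $\alpha:T_\Psi\to[-1,1]$ satisfies
\begin{equation*}
\E_{y\in T_\Phi Z}\left|\E_{\tau\in T_\Psi}\,\alpha(\tau)\cyc(\ph,\tau y)\,(f-f_L)(P_{\tau y})\right|\le q^{-cn}.
\end{equation*}
\end{proposition}

\begin{proof}
Put $\lambda=\lfloor L/6\rfloor$ and $\lambda'=\lfloor\lambda/2\rfloor$, and fix $s\ge2\ell+2$ with $s\lambda'\ge n$. Let $\ph_1,\ldots,\ph_{s+2}$ be the rows of $\Psi$ and $\Phi Z$. Let $\cL$ be their module of relations under $Z$, and $\cL_{<d}$ its part of degree less than $d$. If $e$ is the codimension of the span of the $\ph_iZ^j$ with $j<\lambda'$, then $q^e=|\cL_{<\lambda'}|\,q^{n-(s+2)\lambda'}$, which has bounded mean by \eqref{count}. So we may assume $e<\lambda'$. Then
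\begin{equation} \label{size}
|\cL_{<d}|\le q^{(s+2)d-n+\lambda}\qquad\mbox{for } d\ge\lambda.
\end{equation}
Also, each $\ph_iZ^{\lambda-1}$ is a combination of the $\ph_{i'}Z^j$ with $j<\lambda-1$. This gives elements $b_1,\ldots,b_{s+2}\in\cL_{<\lambda}$ which form a basis of $\F_q(t)^{s+2}$.

By Lemma \ref{balanced}, we may assume that the $y\in T_\Phi Z$ under which $\Psi$ has a nonzero relation of degree less than $0.49n$ form a proportion at most $q^{-n/100}$. By \eqref{L1} they contribute $q^{-n/100+O(L)}$, and we discard them. We also discard the $y$ under which the rows of $\Psi$ do not generate $V^*$, since for these $\cyc(\ph,\tau y)=0$ for all $\tau$.

\emph{Step 1: passage to determinants of size two.} Let $y=(1+U\Phi)Z$ be one of the remaining matrices. Choose a basis of the relations for $\Psi$ under $y$ with least sum of degrees. After scaling, it forms a matrix $M$ with $\det M=P_y$ and with row degrees $\kappa_1+\kappa_2=n$, $\kappa_i\ge0.49n$. Put $N=M\Psi(t-y)^{-1}$. As in \eqref{lift}, the rows of $(M,NU)$ form a pair $\mathbf p=(p^{(1)},p^{(2)})\in\cL^2$, and the rows of $N$ are the $N_{p^{(i)}}$. Since $\adj(M)N=\Psi\adj(t-y)$, the coefficients of $N$ span $V^*$. Hence $\mathbf p$ determines $U$.

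For $\tau=1+A\Psi\in T_\Psi$, define the $\F_q[t]$-linear map
\begin{equation*}
\pi_A:\cL\to\F_q[t]^2,\qquad\pi_A(p)=(p_1,p_2)-tN_pA.
\end{equation*}
It does not increase degrees. Let $M_A$ be the matrix with rows $\pi_A(p^{(i)})$. Then $M_A=M-tNA$, and
\begin{equation*}
N\tau^{-1}(t-\tau y)=M_A\Psi,\qquad
P_{\tau y}=P_y\det\big(1-t\Psi(t-y)^{-1}A\big)=\det M_A.
\end{equation*}
So $M_A$ is a basis of the relations for $\Psi$ under $\tau y$, and $\cyc(\ph,\tau y)=1$ if and only if its second column has coprime entries. The inner average in the statement is therefore $\E_A\,\alpha(1+A\Psi)\Theta(M_A)$.

Fix $\kappa_1$, $\kappa_2$ and the leading coefficients of the rows of $M$; there are $O(n)$ choices. Then $\mathbf p$ lies in a fixed coset $\cN$ of $\cL_{<\kappa_1}\times\cL_{<\kappa_2}$, and $|\cN|\le q^{sn+2\lambda}$ by \eqref{size}. The matrix $M_A$ is defined for every $\mathbf p\in\cN$, and has the same row degrees and leading coefficients as $M$, because $\Psi A=0$. Extend the average from the pairs $\mathbf p$ which occur to all of $\cN$, at the cost of a factor $q^{O(L)}$, and apply the Cauchy--Schwarz inequality. It then suffices to prove
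\begin{equation} \label{covariance}
\E_{A,A'}\left|\E_{\mathbf p\in\cN}\,\Theta(M_A)\Theta(M_{A'})\right|\le q^{-n/50+O(L)}.
\end{equation}

\emph{Step 2: proof of \eqref{covariance}.} Extend the maps $\pi_A$ to $\F_q(t)^{s+2}$. They have rank $2$. By Cramer's rule applied to the $\pi_A(b_i)$, the kernel of $\pi_A$ is spanned by elements of $\cL_{<3\lambda}$. Moreover, $\pi_A(\cL_{<2\lambda})$ contains $(\Delta,0)$ and $(0,\Delta)$ for some $\Delta\ne0$. Translating the $p^{(i)}$ by multiples of their preimages shows that the law of $M_A$ is a mixture of uniform laws on boxes. So $\E_\cN|\Theta(M_A)|\le q^{O(L)}$ by Lemma \ref{box}.

Let $j$ be the rank of $\pi_{A'}$ on $\ker\pi_A$. We bound the inner average in \eqref{covariance} by conditioning on $M_A$.

If $j=2$, then $\pi_{A'}(\cL_{<6\lambda}\cap\ker\pi_A)$ contains $(\Delta,0)$ and $(0,\Delta)$ for some $\Delta\ne0$. So the conditional law of $M_{A'}$ is a mixture of uniform laws on boxes, and Lemma \ref{box} gives the bound $q^{-n/50+O(L)}$.

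If $j=1$, choose $p\in\cL_{<3\lambda}\cap\ker\pi_A$ with $\pi_{A'}(p)\ne0$, and translate $p^{(i)}$ by $z_ip$, where $\deg z_i<\kappa_i-3\lambda$. The determinant of $M_{A'}$ is affine in $(z_1,z_2)$ over $\F_q[t]$. It is not constant, since $M_{A'}$ is nonsingular. So it equals $P_0$ with conditional probability at most $q^{-0.49n+3\lambda}$, which gives the bound $q^{0.51n+O(L)}$.

If $j=0$, we use the bound $q^{n+O(L)}$.

It remains to estimate the probabilities of the last two cases. For $u\in V$, consider the linear form $p\mapsto N_pu$. It determines $u$ modulo a subspace of dimension at most $e$, because the $N_p$ include the rows $\ph_i\adj(t-Z)$. If it vanishes on a given subspace of $\F_q(t)^{s+2}$ of codimension at most $3$, then it is determined by its values at three of the $b_i$. So this happens for at most $q^{4\lambda}$ vectors $u$. Now $\pi_{A'}(p)=tN_p(A-A')$ on $\ker\pi_A$. Given $A$, the two columns of $A-A'$ are independent and uniform in $\ker\Psi$. Revealing them in turn, we get $\Pr(j\le1)\le q^{-n+O(L)}$ and $\Pr(j=0)\le q^{-2n+O(L)}$. This proves \eqref{covariance}.
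\end{proof}

\section{Fibers over regular elements} \label{section fibers}

\subsection{Notations}
Let $a\in G$ be regular, and take $P_0=P_a$. Put $m=\lceil n^{2/3}\rceil$. With $\Psi$ and $\ph$ as above, define
\begin{equation*}
K^+(y)=\cyc(\ph,y)f(P_y),\qquad K(y)=\cyc(\ph,y)(f-f_m)(P_y).
\end{equation*}
Then $0\le K^+\le q^n$ and $|K^+-K|\le q^{o(n)}$. The function $K^+$ is supported on the $\GL_n(\F_q)$-class of $a$, and the number of $\ph$ with $\cyc(\ph,a)=1$ is the order of the centralizer of $a$ in $\GL_n(\F_q)$. Therefore
\begin{equation} \label{mean}
\overline K:=\E K^+(w(g))=|\GL_n(\F_q)|\Pr(w(g)=a).
\end{equation}
We have to show that $\overline K-(q-1)$ is negligible.

Choose a random \emph{frame}: a pair of matrices $U_*$, $\Phi_*$, of sizes $n\times2m$ and $2m\times n$ and of rank $2m$, with $\Phi_*U_*=0$. Let $H$ be the abelian group of all $1+U_*X\Phi_*$, where $X$ is a $2m\times2m$ matrix. Let $H_1$ be the subgroup for which $X$ is supported on the upper left $m\times m$ block.

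\subsection{The major arcs}

\begin{lemma} \label{major}
The difference $\E(K^+-K)(w(g))-(q-1)$ is negligible.
\end{lemma}

\begin{proof}
For random $y\in G$ we have $\E K^+(y)=q-1$, as in \eqref{mean}. By \eqref{rank one}, given $\cyc(\ph,y)=1$ the polynomial $P_y$ is uniform among those with constant term $(-1)^n$. So $\E K(y)=0$, and it suffices to compare $w(g)$ with $y$.

Let $D_{\ph,y}$ be the characteristic polynomial of $y$ on the common kernel of the $\ph y^i$. Then $\cyc(\ph,y)=\sum_{D\mid D_{\ph,y}}\mu(D)$, where $\mu$ is the M\"obius function. Fix a small $\eps>0$. Restricting to $\deg D\le\eps n$ changes $K^+-K$ by at most $q^{o(n)}\mathbf 1(\df(\ph,y)>\eps n)$. This has negligible mean in both cases, by Corollary \ref{defect} for $w$ and for $x_1$. For squarefree $D$, the probability over $\ph$ that $D\mid D_{\ph,y}$ depends only on the module $V/D(y)V$, and is zero if $t\mid D$. If $\theta$ vanishes on $\cI(\Delta,m)$, then $\theta(P_y-P_0)$ depends only on $P_y$ modulo $\Delta$ and on the coefficients of $t^{n-1},\ldots,t^{n-m}$. So Proposition \ref{local} applies to each of the $q^{O(\eps n)}$ pairs $(D,\theta)$, with error $q^{-c_0n+O(\eps n)}$.
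\end{proof}

\subsection{Flatness and decorrelation}
The function $K^+$ is concentrated on an exponentially small set. The next lemma shows that averaging over $H$ or $H_1$ makes it almost bounded.

\begin{lemma} \label{flat}
Let $\tau$ be either $1$ or a random element of $T_\Psi$, and let $H'$ be $H$ or $H_1$. Put $S^+=\E_{\rho\in H'}K^+(\tau w(\rho g))$. For every $\eps>0$,
\begin{equation*}
\frac{\E\max(S^+-q^{\eps n},0)}{1+\E S^+}\quad\mbox{is negligible.}
\end{equation*}
\end{lemma}

\begin{proof}
Call a tuple $h$ \emph{good} if every nonzero $\xi$ in the row space of $\Phi_*$ has $\df(\xi,w(h)\tau)\le\eps n/3$. Let $S'$ be the part of $S^+$ coming from the $\rho$ for which $\rho g$ is good. The tuple $h=\rho g$ is independent of the frame. If $K^+(\tau w(h))\ne0$, then $w(h)\tau$ is regular, so a random $\xi$ violates the condition with probability at most $\sum_D q^{-\deg D}$, where $D$ runs over the divisors of $P_0$ of degree greater than $\eps n/3$. Hence $\E(S^+-S')\le q^{-\eps n/3+o(n)}\,\E S^+$.

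Since $S'$ is unchanged when $g$ is replaced by $\rho g$ with $\rho\in H'$, we have
\begin{equation} \label{planted}
\E\,S'\mathbf 1(S'>q^{\eps n})\le\E\,K^+(\tau w(g))\mathbf 1(S'>q^{\eps n}).
\end{equation}
The term $X=0$ contributes at most $q^{n-m^2}\le1$ to $S'$. Let $S_i'$ be the contribution of those $X$ whose first nonzero row is the $i$th. Let $u_i$ be the $i$th column of $U_*$. We take $U=u_i$, with $\tau$, $\Psi$ and the rest of the frame as side data. For such $X$, let $\xi_X\ne0$ be the $i$th row of $X\Phi_*$. Then $w(\rho g)\tau=(1+u_i\xi_X)Y_X$, where $Y_X$ is known. So $S_i'\le S_i''(u_i)$ for the known function
\begin{equation*}
S_i''(u)=\frac1{|H'|}\sum_X\mathbf 1\big(\df(\xi_X,Y_X)\le\eps n/3\big)\,f\big(P_{(1+u\xi_X)Y_X}\big),\qquad u\in\ker\Phi_*.
\end{equation*}
By \eqref{rank one}, $\sum_uS_i''(u)\le q^{n+\eps n/3}$. So at most $q^{n-\eps n/2}$ vectors $u$ have $S_i''(u)>q^{\eps n}/(4m)$. If $S'>q^{\eps n}$, then $u_i$ is such a vector for some $i$. By Proposition \ref{unpredictable}, the right side of \eqref{planted} is at most $2m(q^{n-\delta n^2}+q^{-\delta n}\,\E S^+)$.
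\end{proof}

\begin{lemma} \label{decorrelation}
Let $\alpha:T_\Psi\to[-1,1]$ be determined by $\Psi$, the first $m$ columns of $U_*$, the first $m$ rows of $\Phi_*$, and the family $(w(\sigma g))_{\sigma\in H_1}$. Let $\rho$ be random in $H$. Then
\begin{equation*}
\E\left|\E_{\tau\in T_\Psi}\,\alpha(\tau)K(\tau w(\rho g))\right|
\end{equation*}
is negligible, uniformly in the rule defining $\alpha$.
\end{lemma}

\begin{proof}
Let $\eta$ be small, and let $L$, $s$, $c$ be as in Proposition \ref{bilinear}. Split the inner average into two parts according to $f-f_m=(f-f_L)+(f_L-f_m)$. By \eqref{L1} it is always at most $q^{o(n)}$ in absolute value. So it suffices to show that each part is negligible outside a negligible event.

Write $\rho=1+U_*X\Phi_*$. Outside a negligible event, the lower right $m\times m$ block of $X$ has rank at least $m'=\lceil m/2\rceil$. Fix such an $X$, and perform Gaussian elimination on an invertible $m'\times m'$ submatrix of this block. This is a change of frame which preserves its law and its first $m$ columns and rows. Afterwards,
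\begin{equation*}
\rho=1+u_1\ph_1+\cdots+u_{m'}\ph_{m'}+\rho',
\end{equation*}
where $u_1,\ldots,u_{m'}$ and $\ph_1,\ldots,\ph_{m'}$ now denote the last $m'$ columns and rows of the frame, and $\rho'$ involves only the other columns and rows.

\emph{The part $f-f_L$.} Let $U$ and $\Phi$ consist of $u_1,\ldots,u_s$ and $\ph_1,\ldots,\ph_s$. Write $\rho=\sigma\rho_0$ with $\sigma=1+U\Phi$, and put $h=\rho_0g$. At the cost of a factor $q^{o(n)}$ in probabilities, we may take $\Phi$ to be uniform and $U$ to be uniform subject to $\Phi U=0$, independently of the rest of the frame. The tuple $\sigma h$ is uniform and independent of $\Psi$ and $\Phi$. So outside a negligible event, the coset $T_\Phi w(\sigma h)$ satisfies the conclusion of Proposition \ref{bilinear}. Then the average over $\tau$ exceeds $q^{-cn/2}$ in absolute value for a proportion at most $q^{-cn/2}$ of this coset.

Apply Proposition \ref{unpredictable} to the tuple $h$, with $\Psi$, $\Phi$ and the rest of the frame as side data. By \eqref{perturb}, both $\alpha$ and $\sigma^{-1}w(\sigma h)$ are known. So $w(\sigma h)=w(\rho g)$ lies in the exceptional part of the coset with negligible probability.

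\emph{The part $f_L-f_m$.} Write $\tau=(1+u\ph)\tau'$ with $\tau'=1+u'\ph'$, and put $y=\tau'w(\rho g)$. Fix $\theta$ of height greater than $m$ and at most $L$. By \eqref{rank one}, the average over $u$ of the corresponding term has the same absolute value as $\cyc(\ph,y)$ times the Fourier coefficient of $u\mapsto\alpha(\tau)$ at the linear form
\begin{equation*}
\xi_\theta(u)=\theta\big(t\,\ph\adj(t-y)\,u\big),\qquad u\in\ker\ph.
\end{equation*}
We claim that if a covector $\xi$ is determined by $g$, $\Psi$, $u'$ and the first $m$ columns and rows of the frame, then
\begin{equation} \label{middle}
\Pr\big(\cyc(\ph,y)=1\mbox{ and }\xi=\xi_\theta\mbox{ on }\ker\ph\big)\le q^{-n+O(L)}.
\end{equation}
Take $\xi$ to be the most likely value given these data. Then Parseval's identity bounds the mean square of the term by $q^{-n+O(L)}$. Summing over $\theta$ gives $q^{-n/2+O(L)}$, which is negligible. So it remains to prove \eqref{middle}.

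Suppose that the event in \eqref{middle} occurs, and write $\xi=\ph z(y)$ with $z\in\F_q[t]$. Let $\omega(Q)$ be the coefficient of $t^{n-1}$ in the residue of $Q$ modulo $P_y$. Then $\xi u=\omega(z\,\ph\adj(t-y)u)$, and hence $\theta(tQ)=\omega(zQ)$ whenever $\deg Q<n-1$. If $\theta$ vanishes on $\cI(\Delta,L)$, then $\omega(z\Delta t^i)=0$ for $i<n-2L-1$, so the residue of $z\Delta$ has degree at most $2L$. Thus $(\ph,\xi)$ has a nonzero relation under $y$ of degree at most $2L$. Let $p=(p_1,p_2)$ be one of least degree $d$. Then $p_2\ne0$, and $\theta(tp_2Q)=-\omega(p_1Q)=0$ for $\deg Q<n-1-d$. So $\theta$ has height at most $d+1$. We conclude that $m\le d\le2L$. Put $N=(p_1\ph+p_2\xi)(t-y)^{-1}$, a row with $d$ independent coefficients.

Suppose first that $N\tau'u_i=0$ for all $i\le m'$. The triple $(y,\ph,\tau')$ is independent of the frame, and since $y$ is regular it leaves at most $q^{3d+2}$ possibilities for $(p,\xi)$. So this case has probability $O(\sum_{d\ge m}q^{3d-dm'})\le q^{-n}$.

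Suppose now that $N\tau'u_i\ne0$ for some $i$. Let $h=(1-u_i\ph_i)\rho g$, a uniform tuple which does not involve $\ph_i$. Put $W=w(h)$ and $y_0=\tau'W$. By \eqref{perturb}, with the $v_j$ evaluated at $h$, we have $y=y_0+\sum_j\tilde u_j\ph_iv_j^{-1}W$ for some vectors $\tilde u_j$ with $\tilde u_1=\tau'u_i$. The polynomials $Q_j=N\tilde u_j$ have degree less than $2L$, and $Q_1\ne0$. From
\begin{equation*}
N(t-y_0)=p_1\ph+p_2\xi+\sum_jQ_j\,\ph_iv_j^{-1}W
\end{equation*}
we obtain
\begin{equation} \label{linear in phi}
\ph\,p_1(y_0)+\xi\,p_2(y_0)+\ph_i\sum_jv_j^{-1}WQ_j(y_0)=0.
\end{equation}
Fix $i$, $p$ and the $Q_j$; there are $q^{O(L)}$ choices. The last matrix in \eqref{linear in phi} differs by rank $O(L)$ from the value at $h$ of the nonzero element $\sum_jv_j^{-1}wQ_j(w)$ of $\F_q[F]$. By Lemma \ref{coincidences}(ii), its kernel has expected size $q^{O(L)}$. Given everything else, $\ph_i$ takes each value with probability at most $q^{-n+o(n)}$. So \eqref{linear in phi} has probability at most $q^{-n+O(L)}$. This proves \eqref{middle}.
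\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $\tau\in T_\Psi$, put $S(\tau)=\E_{\rho\in H}K(\tau w(\rho g))$. Norms and inner products below refer to the uniform probability measure on $T_\Psi$. We first show that $\E\|S\|_1$ is negligible.

For a small $\eps>0$, define
\begin{equation*}
\alpha_h(\tau)=\min\big(\E_{\sigma\in H_1}K(\tau w(\sigma h)),\ q^{\eps n}\big),\qquad
\widetilde S=\E_{\rho\in H}\,\alpha_{\rho g},\qquad R=S-\widetilde S.
\end{equation*}
Then $R\ge0$ and $\widetilde S\ge-q^{o(n)}$. By Lemma \ref{flat} for $H_1$ and $\eps/2$, together with \eqref{L1}, the mean of $\|R\|_1$ is negligible. By Lemma \ref{decorrelation} applied to $q^{-\eps n}\alpha_g$, the mean of $\langle\widetilde S,S\rangle$ is negligible if $\eps$ is small enough. Since
\begin{equation*}
\|\widetilde S\|_2^2=\langle\widetilde S,S\rangle-\langle\widetilde S,R\rangle\le\langle\widetilde S,S\rangle+q^{o(n)}\|R\|_1,
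\end{equation*}
it follows that $\E\|S\|_1\le q^{-3c_1n}$ for some $c_1>0$.

Next we pass from the average over $\tau$ to the value at $\tau=1$. Let $\tau_0=1+A\Psi$ be random in $T_\Psi$. Replacing $g$ by $\tau_0g$, and conjugating the frame by $\tau_0$, does not change the law of $S$. After this replacement, $S(\tau)=S^*(\tau\tau_0)$, where
\begin{equation*}
S^*(\tau)=\E_{\rho\in H}K\big(\tau\,\tau_0^{-1}w(\tau_0\rho g)\big).
\end{equation*}
Take $U=A$, with $\Psi$ and the frame as side data. Then $S^*$ is known. Outside a negligible event we have $\|S^*\|_1\le q^{-2c_1n}$, so that $|S^*|\le q^{-c_1n}$ on all but a proportion $q^{-c_1n}$ of $T_\Psi$. By Proposition \ref{unpredictable}, there exists $c_2>0$ such that
\begin{equation*}
\Pr\big(|S(1)|>q^{-c_1n}\big)\le q^{-c_2n}.
\end{equation*}

Finally, apply Lemma \ref{flat} with $\tau=1$, $H'=H$ and $\eps=c_2/2$. Here $\E S^+=\overline K$ and $|S(1)|\le S^++q^{o(n)}$. So for some $c_3>0$,
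\begin{equation*}
|\E K(w(g))|=|\E S(1)|\le q^{-c_1n}+q^{-c_2n/2+o(n)}+q^{-c_3n}(1+\overline K).
\end{equation*}
By Lemma \ref{major}, $|\overline K-(q-1)|$ is at most a negligible multiple of $1+\overline K$. Hence it is negligible, uniformly in $a$. In view of \eqref{mean}, this proves Theorem \ref{main}.

\subsection{Remarks}
We record the sources of some of the ideas used above.

(i) The exposure argument of Lemma \ref{coincidences} was applied to word maps on classical groups by Larsen and Shalev \cite{LS}, and was developed by Eberhard and Jezernik \cite{EJ}. Its interpretation in terms of submodules of free $\F_q[F]$-modules is due to Ernst-West, Puder and Seidel \cite{EPS}. They proved that fixed statistics of $w(g)$, such as the moments of the number of fixed vectors, have the same limit for all non-powers. Their work is the closest precedent for Lemma \ref{direct} and Proposition \ref{local}, where the degree of $Q$ may be proportional to $n$.

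(ii) The averaging over $d$ in Lemma \ref{greedy} is a linear version of the pinning argument; see \cite{CKPZ}. Lemma \ref{transport} combines Marton's coupling \cite{Ma} with the leftover hash lemma \cite{ILL}. The polynomial Freiman--Ruzsa theorem was used by Abbe, Sandon, Shashkov and Viazovska \cite{ASSV}, in the study of Reed--Muller codes, to reduce a question about entropy to one about subspaces. Lemma \ref{containers} serves a similar purpose.

(iii) Formula \eqref{rank one} and the minimal bases of relations in Section \ref{section perturbations} are standard in the theory of linear systems; see \cite{Fo}. The proof of Lemma \ref{box} is a function field version of Estermann's treatment \cite{Es} of the equation $ad-bc=h$ by Kloosterman sums.

\begin{thebibliography}{99}

\bibitem{ASSV} E. Abbe, C. Sandon, V. Shashkov, M. Viazovska, \emph{Polynomial Freiman--Ruzsa, Reed--Muller codes and Shannon capacity}, preprint, 2024.

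\bibitem{BG} E. Breuillard, I. Glazer, \emph{Word maps and random words}, arXiv:2502.00417.

\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborov\'a, \emph{Information-theoretic thresholds from the cavity method}, Adv. Math. 333 (2018).

\bibitem{EJ} S. Eberhard, U. Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. 227 (2022).

\bibitem{EPS} D. Ernst-West, D. Puder, M. Seidel, \emph{Word measures on $\GL_N(q)$ and free group algebras}, arXiv:2110.11099.

\bibitem{Es} T. Estermann, \emph{\"Uber die Darstellungen einer Zahl als Differenz von zwei Produkten}, J. Reine Angew. Math. 164 (1931).

\bibitem{Fo} G. D. Forney, \emph{Minimal bases of rational vector spaces, with applications to multivariable linear systems}, SIAM J. Control 13 (1975).

\bibitem{GS} S. Garion, A. Shalev, \emph{Commutator maps, measure preservation, and $T$-systems}, Trans. Amer. Math. Soc. 361 (2009).

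\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{ILL} R. Impagliazzo, L. Levin, M. Luby, \emph{Pseudo-random generation from one-way functions}, Proc. 21st ACM Symposium on Theory of Computing, 1989.

\bibitem{La} M. Larsen, \emph{How random are word maps?}, in: Thin groups and superstrong approximation, MSRI Publ. 61, Cambridge Univ. Press.

\bibitem{LS} M. Larsen, A. Shalev, \emph{Fibers of word maps and some applications}, J. Algebra 354 (2012).

\bibitem{LST} M. Larsen, A. Shalev, P. H. Tiep, \emph{Probabilistic Waring problems for finite simple groups}, Ann. of Math. 190 (2019).

\bibitem{Ma} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986).

\bibitem{Ne} B. H. Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. 66 (1949).

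\bibitem{Sh} A. Shalev, \emph{Some results and problems in the theory of word maps}, in: Erd\H{o}s centennial, Bolyai Soc. Math. Stud. 25, 2013.

\bibitem{TV} T. Tao, V. Vu, \emph{Additive combinatorics}, Cambridge Univ. Press, 2006.

\bibitem{We} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948).

\end{thebibliography}

\end{document}
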